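# A wild Lefschetz theorem and sharp bounds for tamifying covers

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a normal quasi-projective variety in characteristic $p$, every smooth complete intersection curve of large enough degree preserves the monodromy of all local systems with ramification bounded by a given divisor. The degree bound is explicit and independent of the rank. This answers a question of Deligne. We also sharpen the boundedness theorem of Esnault and Srinivas. We determine the least degree of a cover that kills wild ramification along the boundary divisors, and bound it polynomially in the conductor. On affine varieties we make the cover étale, and we construct étale covers of controlled degree that kill wild ramification everywhere.

## 1. Introduction

Let $k$ be algebraically closed of characteristic $p>0$, and let $\ell\ne p$ be a prime. Let $\bar X$ be a normal projective variety of dimension $d$ over $k$, and let $X\subset\bar X$ be a dense open subset. Let $Z_i$ be the prime divisors contained in $\bar X\setminus X$. Put $Z=\sum Z_i$, and fix $D=\sum b_iZ_i$ with integers $b_i\ge0$.

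A *transversal curve* to $Z_i$ is a smooth locally closed curve meeting $Z_i$ transversally at a point $z$. We require that $\bar X$ and $Z_i$ are smooth at $z$ and that $\bar X\setminus X=Z_i$ near $z$. Such a curve gives a map $G_K\to\pi_1(X)$, where $K\cong k((t))$ is its local field at $z$.

Let $\pi_1(X,D)$ be the largest quotient of $\pi_1(X)$ that kills the upper ramification groups $G_K^u$, $u>b_i$, for all $i$ and all transversal curves to $Z_i$. A cover or local system has *breaks bounded by $D$* if it factors through $\pi_1(X,D)$. This holds if its Swan conductors on curves are bounded by $D$, as in [ES], or if its logarithmic conductors are, as in [HT].

### Previous results

**Covers.** Let $X$ be smooth. Esnault and Srinivas [ES, Thm. 1.1] proved that a $\bar{\mathbb Q}_\ell$-local system of rank $\le r$ and Swan conductors bounded by $D$ becomes tame outside codimension 2 on a finite, generically étale cover of bounded degree. Their bound is $(|Q|\cdot|Q|!)!$, where $Q$ is the wild monodromy group of a push-forward to affine space. The order $|Q|$ is bounded in [EKS], by an argument that is exponential in the conductor.

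**Curves.** That theorem was offered as evidence for a question of Deligne: *does a single curve in $X$ preserve the monodromy groups of all these local systems?* The answer was known to be yes in three cases:

- tame local systems (Drinfeld [Dr]; see also [EK]);
- rank one, with $\bar X$ smooth and normal crossings boundary (Kerz–Saito [KS]);
- rank one in general [ES, Thm. 1.2].

In higher rank, the best result I know is due to Hu and Teyssier [HT]. For a fixed finite coefficient ring of residue characteristic $\ell$, and bounded rank and ramification, they find a finite list of hyperplanes such that each local system keeps its monodromy on at least one of them.

### New results

**Theorem A.** *Let $d\ge2$ and let $L$ be an ample line bundle on $\bar X$. Let $\bar C$ be a smooth connected curve that meets $X$ and is the scheme-theoretic intersection of $d-1$ members of $|L|$. Put $C=\bar C\cap X$ and*
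$$\theta=\frac{(D+Z)\cdot L^{d-1}}{L^d}.$$
*If $\theta<1$, the image of $\pi_1(C)\to\pi_1(X,D)$ has index at most $(1-\theta)^{1-d}$. In particular, the map is surjective if $\theta<\frac1{2(d-1)}$.*

Replacing $L$ by $L^{\otimes m}$ divides $\theta$ by $m$, and for large $m$ such curves exist by Bertini's theorem. This gives the following.

**Corollary.** *Deligne's question has a positive answer. One smooth curve $C\subset X$ preserves the monodromy groups of all local systems with breaks bounded by $D$, of every rank and with any coefficients. Restriction to $C$ is fully faithful on these local systems and preserves irreducibility.*

The curve need not be general or transversal to the boundary. Any irreducible hypersurface containing it also preserves monodromy, which answers the form of the question stated in [HT]. Only ramification on the smooth locus of $\bar X$ is bounded, so the sharper question at the end of [ES, §5] is answered too.

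For $\mathbb A^d\subset\mathbb P^d$ with $D=bZ$, every smooth complete intersection curve of multidegree $(m,\dots,m)$ meeting $\mathbb A^d$ works once $m>2(d-1)(b+1)$. Linear growth in $b$ is necessary. Indeed, if $m\le b$ and $f$ is one of the equations of $C$, then for general $\lambda\in k$ the cover $y^p-y=\lambda f$ is connected, has breaks bounded by $D$, and splits over $C$.

We turn to covers. For a $\bar{\mathbb Q}_\ell$-local system $\mathcal F$ on $X$, let $q(\mathcal F)$ be the largest order of the image of wild inertia at the generic points of the $Z_i$, or $1$ if there are none. A finite normal connected cover $X'\to X$ *tamifies $\mathcal F$ along $Z$* if $\mathcal F$ is tame along every boundary divisor of the normalization of $\bar X$ in $X'$. Such a cover tamifies $\mathcal F$ outside codimension 2 in the sense of [ES].

**Theorem B.**

1. *The least degree of a finite, generically étale cover that tamifies $\mathcal F$ along $Z$ is exactly $q(\mathcal F)$.*
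2. *If $X$ is affine, a finite **étale** cover of degree at most $p\,q(\mathcal F)$ tamifies $\mathcal F$ along $Z$.*
3. *If $\mathcal F$ has rank $\le r$ and breaks bounded by $D$, and $b=\max(1,\max_i b_i)$, then*
$$q(\mathcal F)\le(4p)^{r(r+1)}\,b^r.$$
*The exponent of $b$ is optimal.*

So the constant in [ES, Thm. 1.1] can be taken polynomial in $b$ and independent of $X$, $d$ and $\ell$.

The last theorem has no exceptional set. A *valued point* of $X$ is a map $\operatorname{Spec}E\to X$ together with a Krull valuation on the field $E$, trivial on $k$. Let $w(\mathcal F)$ be the largest order of the image of wild inertia at a valued point. Call $\mathcal F$ *tame* if $w(\mathcal F)=1$. This implies tameness on every curve and along every divisor of every normal compactification.

**Theorem C.** *Let $X$ be affine. Then $\mathcal F$ becomes tame on a connected finite étale cover of degree at most $(p\,w(\mathcal F))^{2(d+1)!}$, and every such cover has degree at least $w(\mathcal F)$. If $\mathcal F$ has a residual representation in $GL_r(\mathbb F_{\ell^a})$ and $a_p$ is the $p$-part of $a$, then*
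$$w(\mathcal F)\le r!\,\big(\ell^{2(p-1)}a_p\big)^r.$$

For example, as $a$ ranges over all integers prime to $p$, the residual monodromy groups can be arbitrarily large, yet the degree is bounded in terms of $p,\ell,r,d$ alone. No ramification bound is needed for this. For arbitrary $\bar{\mathbb Q}_\ell$-coefficients, I do not prove that $w(\mathcal F)$ is bounded in terms of $(X,r,D)$.

## 2. Taylor expansions on covers with bounded breaks

Let $x_1,\dots,x_d$ be étale coordinates on a smooth variety. On any étale scheme over it there is a unique $k$-algebra map $\tau:\mathcal O\to\mathcal O[[h_1,\dots,h_d]]$ that is the identity modulo $(h)$ and sends $x_j$ to $x_j+h_j$. We write $\tau(f)=\sum_I\partial^{[I]}f\cdot h^I$. The $\partial^{[I]}$ are the Hasse derivatives. We use the same notation for finite separable extensions of $k((t))$.

The first lemma is a form of the well-known relation between ramification breaks and the radius of a disc on which a cover splits; compare [AS].

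**Lemma 2.1.** *Let $K'/k((t))$ be a finite Galois extension with upper breaks $\le b$, where $b\ge0$. Normalize $v(t)=1$. Then for all $f\in K'$ and $n\ge0$,*
$$v(\partial_t^{[n]}f)\ge v(f)-n(b+1).$$

*Proof.* The claim is clear for the trivial extension, so assume the Galois group $G$ is nontrivial. Write $K'=k((z))$, $O=k[[z]]$ and $t=\varphi(z)$. Put $\omega_\sigma=\sigma z-z$, and let $\alpha$ be one of the $\omega_\sigma$, $\sigma\ne1$, of largest valuation. Weierstrass preparation gives
$$\varphi(z+W)-\varphi(z)=U(W)\prod_{\sigma\in G}(W-\omega_\sigma),\qquad U\in O[[W]]^\times .$$
Since $\alpha/\omega_\sigma\in O$ for $\sigma\neq1$, there is $\beta\in K'$ with
$$\varphi(z+\alpha W)-\varphi(z)\in\beta\,(W+W^2O[[W]]),\qquad v(\beta)=v(\alpha)+\sum_{\sigma\ne1}v(\omega_\sigma).$$
By the formula for the Herbrand function [Se1, IV, §3, Lemma 3], $v(\beta)-1$ is the largest upper break. So $v(\beta)\le b+1$.

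A series in $W+W^2O[[W]]$ has a compositional inverse of the same form. Put $h=\beta H$. Solving $\varphi(\tau(z))=t+h$ gives
$$\tau(z)\in z+\alpha H\,O[[H]]\subset z\,(1+H\,O[[H]]).$$
Hence $\tau(f)\in f\cdot O[[H]]$ for all $f\in K'$. The coefficient of $H^n$ is $\beta^n\partial_t^{[n]}f$. ∎

Now let $Y\to X$ be a connected Galois étale cover with breaks bounded by $D$. Let $\pi:\bar Y\to\bar X$ be the normalization of $\bar X$ in $Y$, and put $R=D+Z$. The next estimate holds at *every* smooth point of $\bar X$, however singular $Z$ and $\bar Y$ are there.

**Lemma 2.2.** *Let $U\subset\bar X$ be a smooth affine open subset with étale coordinates, on which $R$ has an equation $g$. Put $B=\mathcal O(\pi^{-1}U)$. Then $g^{|I|}\partial^{[I]}B\subset B$ for all $I$.*

*Proof.* The derivatives are regular over $U\cap X$, where $\pi$ is étale. Since $B$ is normal, it suffices to work over the generic point of each $Z_i$ meeting $U$. Let $O$ be the local ring at that point and $O'$ its integral closure in $k(Y)$. We must show
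$$\tau(O')\subset O'[[h_1/g,\dots,h_d/g]].\tag{1}$$

Condition (1) does not depend on the choice of $g$ or of étale coordinates at the generic point of $Z_i$. Indeed, let $x'$ be another coordinate system, with Taylor map $\tau'$. Then $\tau$ is obtained from $\tau'$ by substituting $h'_j=\tau(x'_j)-x'_j\in(h)O[[h]]$, and $h_j'/g\in(h/g)O[[h/g]]$.

We may therefore shrink $U$ and choose coordinates so that $U\setminus X=U\cap Z_i$ is defined by $t=x_1+\dots+x_d$, and $g=t^{b_i+1}$. Fix $j$. Through each point of $U\cap Z_i$ passes a curve on which all $x_l$ with $l\ne j$ are constant. It is a transversal curve with uniformizer $t$, and $\partial_j^{[n]}$ restricts to $\partial_t^{[n]}$ on it.

Let $f\in B$, and suppose that $F=g^n\partial_j^{[n]}f$ has a pole along a prime divisor above $Z_i$. At a general closed point $y$ of that divisor, $1/F$ is regular and vanishes. By going-down, some irreducible curve through $y$ lies over the coordinate curve through $\pi(y)$. On its normalization, at a point above $y$, the function $f$ is regular and $F$ has a pole. This contradicts Lemma 2.1. Hence $\partial_j^{[n]}B\subset g^{-n}B$.

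We have $\partial_j^{[n]}t^{-a}\in k\,t^{-a-n}$, so the Leibniz rule gives $\partial_j^{[n]}(t^{-a}B)\subset t^{-a}g^{-n}B$. Composing over $j$ gives $\tau(B)\subset B[[h/g]]$. Localizing gives (1). ∎

## 3. Proof of Theorem A

The index bound is modelled on Nori's weak Lefschetz theorem [No]. We prove it by counting sections according to their order of vanishing along a curve, as in the algebraization arguments of Hartshorne [Ha] and Bost [Bo].

Keep $Y$, $\bar Y$ and $R$ as above, and let $n$ be the degree of $Y\to X$. Let $C'$ be a connected component of $\pi^{-1}(C)$, of degree $n'$ over $C$. The image of $\pi_1(C)$ in the Galois group has index $n/n'$. So it suffices to prove
$$n/n'\le(1-\theta)^{1-d}.\tag{2}$$

Let $s_1,\dots,s_{d-1}\in H^0(\bar X,L)$ define $\bar C$. Since $\bar C$ is a smooth curve cut out by $d-1$ equations, $\bar X$ is smooth along $\bar C$. In particular $R$ is Cartier near $\bar C$. Put $a=L^d$, so that $\deg L|_{\bar C}=a$ and $\deg R|_{\bar C}=\theta a$. Let $\tilde C$ be the smooth completion of $C'$, and let $\nu:\tilde C\to\bar C$ be the induced map, of degree $n'$.

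Let $V=H^0(\bar Y,\pi^*L^N)$. As $\pi^*L$ is ample,
$$\dim V=\frac{na}{d!}N^d+O(N^{d-1}).\tag{3}$$
Let $\mathcal J$ be the ideal of $C'$ in $Y$. Let $V_i\subset V$ consist of the sections whose restriction to $Y$ lies in $\mathcal J^i\pi^*L^N$. Since $Y$ is integral, $\bigcap_iV_i=0$.

Near $C'$, the $s_j$ form a regular sequence generating $\mathcal J$. So the class of $f\in V_i$ modulo $\mathcal J^{i+1}$ is uniquely of the form
$$\sum_{I\in\mathbb N^{d-1},\ |I|=i}f_I\,s^I,\qquad f_I\in H^0(C',\nu^*L^{N-i}).$$

We claim that $f_I$ extends to a section of $\nu^*(L^{N-i}(iR))$ on $\tilde C$. Near a point of $\bar C$, trivialize $L$ and complete $s_1,\dots,s_{d-1}$ to a system of étale coordinates. By the Leibniz rule, $f_I=(\partial^{[I,0]}f)|_{C'}$. By Lemma 2.2, $g^i\partial^{[I,0]}f$ is regular on $\bar Y$ above this neighbourhood. Pulling back along $\tilde C\to\bar Y$ proves the claim.

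We obtain injections
$$V_i/V_{i+1}\hookrightarrow H^0\big(\tilde C,\nu^*(L^{N-i}(iR))\big)^{\oplus\binom{i+d-2}{d-2}}.$$
The line bundle on the right has degree $n'a\,(N-(1-\theta)i)$. A line bundle of degree $e$ on $\tilde C$ has $h^0=0$ if $e<0$, and $h^0\le e+1$ otherwise. Therefore
$$\begin{aligned}\dim V&\le\sum_{0\le i\le N/(1-\theta)}\binom{i+d-2}{d-2}\Big(n'a\big(N-(1-\theta)i\big)+1\Big)\\&=\frac{n'a}{d!\,(1-\theta)^{d-1}}N^d+O(N^{d-1}).\end{aligned}$$
Comparing with (3) as $N\to\infty$ gives (2).

If $\theta<\frac1{2(d-1)}$, then $(1-\theta)^{d-1}\ge1-(d-1)\theta>\frac12$. The index is then less than $2$, so it is $1$. ∎

## 4. Proof of Theorem B

Choose a stable lattice in $\mathcal F$. The kernel of reduction is a pro-$\ell$ group, so every wild inertia group has isomorphic images under $\mathcal F$ and under its residual representation. In Theorems B and C we may therefore work with the residual representation, that is, with a torsor under a finite group $G\subset GL_r(\bar{\mathbb F}_\ell)$.

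### Three lemmas

The splitting in the first lemma is due to Kuhlmann, Pank and Roquette [KPR].

**Lemma 4.1.** *Let $E$ be a complete real-valued field of characteristic $p$. Let $\rho:G_E\to G$ be a continuous homomorphism to a finite group, and let $Q$ be the image of the wild inertia group $P$. Then $\rho$ becomes tame over a separable extension of degree $|Q|$, and over no extension of smaller degree.*

*Proof.* The group $G_E/P$ is an extension of the Galois group of the residue field, which has characteristic $p$, by a group of order prime to $p$. Hence $\operatorname{cd}_p(G_E/P)\le1$. By [Se2, I, §3.4], $G_E=P\rtimes H$ for a closed subgroup $H$. The subgroup $(P\cap\ker\rho)H$ has index $|Q|$ and meets $P$ inside $\ker\rho$. Its fixed field is the required extension.

Conversely, an open subgroup that meets $P$ inside $\ker\rho$ has index at least $|Q|$. ∎

**Lemma 4.2.** *Let $K=k((t))$, and let $\rho:G_K\to GL_r(\bar{\mathbb F}_\ell)$ have breaks $\le b$, where $b\ge1$. Then the image $Q$ of wild inertia has order at most $(4p)^{r(r+1)}b^r$.*

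*Proof.* As $Q$ is a $p$-group and $\ell\neq p$, it is monomial in a suitable basis. Its subgroup $Q_0$ of diagonal matrices is generated by $r$ elements. The quotient $Q/Q_0$ is a $p$-subgroup of the symmetric group $S_r$, so
$$[Q:Q_0]\le p^{(r-1)/(p-1)}\le2^{r-1}.$$
Hence the Frattini quotient $\bar Q$ of $Q$ has order at most $2^{r-1}p^r$.

Write $\rho(G_K)=Q\rtimes\langle c\rangle$, with $c$ of order prime to $p$. Let $e$ be the order of the automorphism induced by $c$ on the $\mathbb F_p$-vector space $\bar Q$. By Cayley–Hamilton, $e\le|\bar Q|$. By Burnside's theorem on coprime automorphisms, $c^e$ centralizes $Q$.

Thus $Q_0\times\langle c^e\rangle$ is a subgroup of index at most $M=4^{r-1}p^r$. Let $K'/K$ be the corresponding extension. Over $K'$ the breaks are at most $\psi_{K'/K}(b)\le Mb$, and $Q_0$ is a quotient of $\rho(G_{K'})$.

By Artin–Schreier–Witt theory, a character of $G_{K'}$ of order $p^n$, $n\ge1$, has break at least $p^{n-1}$. So $Q_0$ has exponent at most $pMb$, and
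$$|Q|\le2^{r-1}(pMb)^r\le(4p)^{r(r+1)}b^r.\qquad∎$$

For a $k$-algebra $A$, let $\mathcal M(A)$ be the space of multiplicative non-archimedean seminorms on $A$ that are trivial on $k$, with the topology of pointwise convergence. Let $\mathcal H(z)$ be the completed residue field of $z\in\mathcal M(A)$. The next lemma uses Abhyankar's device of polynomials of the form $h(T^p)+T$.

**Lemma 4.3.** *Let $\Sigma_1,\dots,\Sigma_s\subset\mathcal M(A)$ be compact. For each $j$, suppose given:*

- *a monic $P_j\in A[T]$ of degree $n\geq1$ whose discriminant vanishes nowhere on $\Sigma_j$;*
- *an element $c_j\in A$ such that $|c_j|>1$ and $|c_j|>|c_l|$ on $\Sigma_j$, for all $l\ne j$.*

*Then there is a finite étale $A$-algebra $A'$ of degree $pn$ such that, for all $j$ and all $z\in\Sigma_j$, every field factor of $A'\otimes_A\mathcal H(z)$ contains a root of $P_j$.*

*Proof.* Write $P_l=T^n+\sum_{i<n}a_{l,i}T^i$ and put
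$$\Phi_N(T)=T^{pn}+\sum_{i<n}\Big(\sum_la_{l,i}\,c_l^{Np(n-i)}\Big)T^{pi}+T .$$
This polynomial is monic with derivative $1$. So $A'=A[T]/(\Phi_N)$ is finite étale of degree $pn$.

As $N\to\infty$, the coefficients of $c_j^{-Npn}\Phi_N(c_j^NS)$ converge uniformly on $\Sigma_j$ to those of $P_j(S^p)$. The roots $\xi$ of these monic polynomials are therefore uniformly bounded, and $|P_j(\xi^p)|\to0$ uniformly. So the distance from $\xi^p$ to the nearest root of $P_j$ tends to $0$ uniformly.

By compactness, the roots of $P_j$ are bounded on $\Sigma_j$ and its discriminant is bounded below. So the distances between distinct roots of $P_j$ are bounded below. For large $N$, Krasner's lemma shows that $\mathcal H(z)(\xi^p)$ contains a root of $P_j$. ∎

### Proof of the theorem

Put $q=q(\mathcal F)$. We may assume $Z\ne0$.

(1) Let $E_i$ be the completion of $k(X)$ at $Z_i$. By Lemma 4.1, $\mathcal F$ becomes tame over a separable extension of $E_i$ whose degree divides $q$. A product of copies of this extension has the form $E_i[T]/(P_i)$, with $P_i$ monic and separable of degree $q$.

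By weak approximation and Krasner's lemma, there is a monic separable $P\in k(X)[T]$ with $E_i[T]/(P)\cong E_i[T]/(P_i)$ for all $i$. The normalization of $X$ in the field generated by a root of $P$ has degree $\le q$ and tamifies $\mathcal F$ along $Z$. By the last assertion of Lemma 4.1, no smaller degree is possible.

(2) Let $X=\operatorname{Spec}A$. Rescaling $T$, we may assume $P\in A[T]$. The valuation of $Z_i$ has no centre on $X$, so the elements of $A$ with no pole along $Z_i$ form a proper $k$-subspace. Since $k$ is infinite, some $c\in A$ has a pole along every $Z_i$. Apply Lemma 4.3 to $P$, $c$ and the finite set of absolute values defined by the $Z_i$. Any connected component of $\operatorname{Spec}A'$ is the required cover.

(3) We use the following result of Esnault, Kindler and Srinivas [EKS, §3 and §4 $(\star)$]. For a Galois cover of $X$ and a general complete intersection curve in $\bar X$, the inertia group of the restricted cover at a point of $Z_i$ is conjugate to the inertia group at the generic point of $Z_i$. (They assume that the boundary is a divisor, which we can arrange by shrinking $X$.) Such a curve is transversal, so Lemma 4.2 gives the bound.

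For optimality, choose $r$ distinct positive integers $m<2r$ prime to $p$. On $\mathbb A^1$, take the direct sum of the characters of order $p^n$ defined by the Witt vectors $(x^m,0,\dots,0)$ of length $n$. Its Swan conductor at infinity is at most $2r^2p^{n-1}$. The Artin–Schreier classes of the $x^m$ are independent at infinity, so $q=p^{nr}$. ∎

## 5. Proof of Theorem C

The lower bound on the degree is the index argument of Lemma 4.1, which applies to any henselian valued field.

For the bound on $w(\mathcal F)$, put $\lambda=\ell^{2(p-1)}$. Then $\lambda\equiv1 \pmod p$, and $\lambda\equiv1\pmod 4$ if $p=2$. Hence $(\ell^{ai}-1)_p\le(\lambda^{ai}-1)_p=(\lambda-1)_p(ai)_p$. Multiplying over $1\le i\le r$ bounds the order of a Sylow $p$-subgroup of $GL_r(\mathbb F_{\ell^a})$ by $r!(\lambda a_p)^r$.

For the upper bound on the degree, fix a power $w$ of $p$ and put
$$M_0=1,\qquad M_d=(pwM_{d-1})^{d+1}.$$
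Then $M_d=(pw)^{e_d}$, where $e_d=(d+1)!\sum_{j=1}^d1/j!<2(d+1)!$. It suffices to prove the following proposition and take a connected component.

**Proposition 5.1.** *Let $A$ be a finitely generated $k$-domain of dimension $\le d$. Let $Y=\operatorname{Spec}B$ be a torsor over $A$ under a finite group $G$, whose wild inertia groups at all valued points have order $\le w$. Then $Y$ becomes tame over a finite étale $A$-algebra of degree $M_d$.*

We recall two facts about valuations, always taken trivial on $k$.

**(V1)** The valuations on a ring, with arbitrary support, form a compact Hausdorff space in the constructible topology [Hu, §2]. In this topology the conditions $|a|\le|b|$ are open and closed. An element $\sigma\in G$ lies in the inertia group of a valuation on $B$ exactly when
$$|a|\le|b|\ne0\ \Longrightarrow\ |\sigma(a)b-a\sigma(b)|<|b\,\sigma(b)|\qquad\text{for all }a,b\in B.$$
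This is a closed condition. The wild inertia group is the Sylow $p$-subgroup of the inertia group.

**(V2)** Suppose $v$ is composed of $v_0$ and a valuation $\bar v$ on the residue field of $v_0$. Then there is an exact sequence of inertia groups
$$1\to I_{v_0}\to I_v\to I_{\bar v}\to1,$$
where $I_{\bar v}$ is taken in the residual Galois extension.

We prove the proposition by induction on $d$. It is trivial if $A=k$. Otherwise choose generators $x_1,\dots,x_e$ of $A$ and put $\|x\|=\max_i|x_i|$. For a finite $A$-algebra $A_1$, define
$$\partial(A_1)=\{z\in\mathcal M(A_1):\|x\|_z=2\}.$$
Each element of $A_1$ is bounded by a fixed power of $\max(1,\|x\|)$, so $\partial(A_1)$ is compact Hausdorff.

Let $E$ be a complete real-valued field over $A$. Say that $Y$ is *strongly tame* over $E$ if it is tame at every composite of the valuation of $E$ with a valuation of its residue field. This property passes to complete extensions of $E$.

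### Step 1: Strong tameness is open and implies tameness

*Claim. The set of $z\in\partial(A_1)$ such that $Y$ is not strongly tame over $\mathcal H(z)$ is compact. If it is empty, $Y$ is tame over $A_1$.*

Let $W$ be the set of valuations of $A_1$ at which $Y$ is wild. By (V1), it is the image of a closed set of valuations of $B\otimes_AA_1$, so it is compact. If $\|x\|_v\le1$, then $A_1$ maps into the valuation ring of $v$, so $Y$ is unramified at $v$. Hence $\|x\|>1$ on $W$. Define $\mathrm{sp}:W\to\partial(A_1)$ by
$$|a|_{\mathrm{sp}(v)}=\inf\{2^{m/n}:\ m\in\mathbb Z,\ n\ge1,\ |a|_v^n\le\|x\|_v^m\}.$$
This map is continuous, because each condition $|a|_v^n\le\|x\|_v^m$ is open and closed. It suffices to show that $\mathrm{sp}(W)$ is the set in the claim.

If $Y$ is not strongly tame over $\mathcal H(z)$, a wild composite valuation restricts to some $v\in W$ with $\mathrm{sp}(v)=z$.

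Conversely, let $v\in W$. In its value group, take the smallest convex subgroup containing $\|x\|_v$ and the largest one not containing it. They decompose $v$ as a composite of three valuations $v_0,v_1,v_2$. The valuation ring of $v_0$ contains the image of $A_1$. So $Y$ is unramified at $v_0$, and its residual torsor is the pullback of $Y$ to the residue field $\kappa(v_0)$. The valuation $v_1$ on $\kappa(v_0)$ has rank one and, suitably normalized, induces $\mathrm{sp}(v)$. Its completion $E$ is thus an extension of $\mathcal H(\mathrm{sp}(v))$.

By (V2), $Y$ is wild at the composite of $v_1$ and $v_2$. This remains true over $E$, since completion changes neither the inertia group of $v_1$ nor its residual extension. So $Y$ is not strongly tame over $\mathcal H(\mathrm{sp}(v))$.

### Step 2: Local solutions

Put $n=wM_{d-1}$.

*Claim. For each $z\in\partial(A)$ there is an étale $\mathcal H(z)$-algebra of degree $n$ over whose field factors $Y$ is strongly tame.*

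By Lemma 4.1, there is a separable extension $E/\mathcal H(z)$ of degree dividing $w$ over which $Y$ is tame for the real valuation. Let $\kappa$ be the residue field of $E$. The valuation is nontrivial, so Abhyankar's inequality gives $\operatorname{trdeg}_k\kappa\le d-1$. Let $\kappa'/\kappa$ be the residual Galois extension, with group $\bar G$. By (V2), its wild inertia groups at all valuations have order $\le w$.

The extension $\kappa'/\kappa$ descends compatibly to $\bar G$-torsors $B_0/A_0$ over all large enough finitely generated subalgebras $A_0\subset\kappa$. Let $H\subset\bar G$ be a $p$-subgroup of order $>w$. By (V1), the valuations of $B_0$ whose inertia group contains $H$ form a compact Hausdorff space. The inverse limit of these spaces is the corresponding space for $\kappa'$, which is empty. So one of them is empty.

There are finitely many such $H$. Hence, for large $A_0$, the torsor $B_0/A_0$ satisfies the hypothesis of the proposition in dimension $\le d-1$. By induction it becomes tame over an étale $A_0$-algebra of degree $M_{d-1}$.

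Extend scalars to $\kappa$ and lift the result to an unramified $E$-algebra. By (V2), $Y$ is strongly tame over each of its factors. Its degree over $\mathcal H(z)$ divides $n$, so a product of copies proves the claim.

By Krasner's lemma and rescaling, this algebra is $\mathcal H(z)[T]/(P)$ for a monic $P\in A[T]$ of degree $n$. For any such $P$, let $U_P\subset\partial(A)$ be the set of points $z'$ such that the discriminant of $P$ is nonzero at $z'$ and $Y$ is strongly tame over all factors of $\mathcal H(z')[T]/(P)$. Step 1, applied to $A[T]/(P)$, shows that $U_P$ is open. Thus the $U_P$ form an open cover of $\partial(A)$.

### Step 3: Refining the cover

*Claim. Every open cover of $\partial(A)$ is refined by a finite cover by compact sets $\Sigma_{m,j}$, with $0\le m\le d$, for which there are $c_{m,j}\in A$ satisfying*
$$|c_{m,j}|>1\quad\text{and}\quad|c_{m,j}|>|c_{m,l}|\ \ (l\ne j)\qquad\text{on }\Sigma_{m,j}.\tag{4}$$

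We begin with the standard refinement by a rational covering, as in rigid geometry. For a finite tuple $g=(g_0,g_1,\dots)$ in $A$ containing $1$, let $\Omega(g)\subset\partial(A)$ be the closed set where $|g_0|=\max_i|g_i|$. Taking products of tuples shows that these sets are stable under finite intersection.

Let $z\ne z'$ be points of $\partial(A)$. Choose a $k$-linear combination $y$ of the $x_i$ with $|y|=2$ at both points. Choose $a\in A$ and a rational number $u/v$, with $v\geq1$, such that $2^{u/v}$ lies strictly between $|a|_z$ and $|a|_{z'}$. For large $N$, the absolute values of $a^vy^N$ and $y^{u+N}$ are in opposite strict order at $z$ and $z'$. Call $g_0$ the element that is larger at $z$, and $g_1$ the other. Then $\Omega(g_0,g_1,1)$ is a neighbourhood of $z$ that misses $z'$.

By compactness, each point has a basis of neighbourhoods of the form $\Omega(g)$. So finitely many sets $\Omega(g^\alpha)$ cover $\partial(A)$ and refine the given cover. Let $f_0,\dots,f_s$ be all the products $x_i\prod_\alpha g^\alpha_{i_\alpha}$ in which at least one $i_\alpha$ is $0$. At every point,
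$$\|f\|:=\max_\mu|f_\mu|=2\prod_\alpha\max_i|g_i^\alpha|\ge2.$$
For each $\mu$, the set where $|f_\mu|=\|f\|$ lies in some $\Omega(g^\alpha)$, and hence in a member of the given cover.

Let $\mathrm{red}(z)\in\mathbb P^s_k$ be the reduction of the $\mathcal H(z)$-point $[f_0:\dots:f_s]$. For a form $h$ over $k$ we have $|h(f)|_z\le\|f\|_z^{\deg h}$, with equality exactly when $h$ does not vanish at $\mathrm{red}(z)$. So $\mathrm{red}(z)$ lies in the closed set $S_0$ defined by the homogeneous relations among the $f_\mu$. This set has dimension $\le d$.

Given $S_m$, let $S_{m,j}$ be its irreducible components. Choose forms $h_{m,j}$ of a common degree, each divisible by a coordinate, such that $h_{m,j}$ vanishes on $S_{m,l}$ for $l\ne j$ but not identically on $S_{m,j}$. Let $S_{m+1}\subset S_m$ be their common zero set. The dimension drops at each step, so $S_{d+1}=\emptyset$. Put $c_{m,j}=h_{m,j}(f)$.

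If $\mathrm{red}(z)\in S_m\setminus S_{m+1}$, exactly one $h_{m,j}$ is nonzero at $\mathrm{red}(z)$. The inequalities (4) then hold at $z$. Moreover, the coordinate dividing $h_{m,j}$ attains $\|f\|_z$. So $z$ lies in a member $U_{m,j}$ of the given cover that depends only on $(m,j)$.

The open subsets of the $U_{m,j}$ defined by (4) therefore cover $\partial(A)$. A finite open cover of a compact Hausdorff space can be shrunk to a compact cover, which proves the claim.

### Step 4: Conclusion

Apply Step 3 to the cover $\{U_P\}$, and choose $P_{m,j}$ with $\Sigma_{m,j}\subset U_{P_{m,j}}$. For each $m$, Lemma 4.3 gives a finite étale $A$-algebra of degree $pn$. Let $A'$ be the tensor product of these $d+1$ algebras. Its degree is $(pn)^{d+1}=M_d$.

Each $z'\in\partial(A')$ lies over a point $z$ of some $\Sigma_{m,j}$. Then $\mathcal H(z')$ contains a root of $P_{m,j}$, and hence a field factor of $\mathcal H(z)[T]/(P_{m,j})$. So $Y$ is strongly tame over $\mathcal H(z')$. By Step 1, $Y$ is tame over $A'$. ∎

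**Remark.** If $X$ is not affine, cover it by $s$ affine open subsets and apply Theorem C to each. The normalization of $X$ in a compositum of the resulting function fields is a finite, generically étale cover on which $\mathcal F$ is tame. Its degree is at most $(p\,w(\mathcal F))^{2s(d+1)!}$.
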